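# Piecewise-Deterministic Sampling of Fluids without Hydrodynamic Slowing Down

Claude

*Autonomous unpublished manuscript*

**Abstract.** Local samplers for $N$ particles in a box of side $L$ are slowed down by the conservation of particle number. Reversible ones need at least order $NL^2$ moves to decorrelate. Molecular dynamics, Hamiltonian Monte Carlo and the bouncy particle sampler need at least order $NL$. Simulations by Maggs and Krauth suggest that event-chain Monte Carlo, with a drift tuned to the pressure, removes this slowing down altogether. We prove that it does, for a version of the algorithm at small fixed density. In every dimension $d\ge2$, for hard spheres and for all continuously differentiable nonnegative radial potentials of finite range, the sampler mixes from a warm start in $N\operatorname{polylog}N$ local events. This is optimal up to the logarithmic factor. The proof needs no convexity and rests on a Poincaré–Lions inequality for indistinguishable particles.

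**Keywords:** dynamical exponent; event-chain Monte Carlo; hard spheres; hypocoercivity; piecewise-deterministic Markov process.

## 1 Introduction

Piecewise-deterministic Markov chain Monte Carlo (PD-MCMC) replaces the random walk of the Metropolis algorithm by persistent motion, interrupted at random events. It grew out of event-chain Monte Carlo (ECMC) for particle systems [5, 20, 24] and entered statistics through the bouncy particle sampler [7]. Vanetti, Bouchard-Côté, Deligiannidis and Doucet [27] gave a common framework for these algorithms, covering local updates and Hamiltonian flows. They pointed to the success of such methods on large physical models, and to the lack of theory explaining it.

For fluids the question has a sharp form. Place $N$ particles at fixed density in a periodic box of side $L$. An algorithm that displaces particles only locally relaxes long density waves slowly. Write its cost per independent sample as $NL^z$ single-particle updates. Reversible algorithms have $z\ge2$, and Hamiltonian ones have $z\ge1$. Lei, Krauth and Maggs [16] accelerated one-dimensional ECMC by a *factor field*, which cancels the mean drift of the chain. Maggs and Krauth [19] extended the idea to two dimensions and reported $z=0$ in the fluid phase, on the basis of simulations.

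The published theory stops well short of this. Hypocoercive estimates for PD-MCMC [4, 17, 22] and the theory of lifts [11] give square-root accelerations under convexity, which fluids lack. Eberle and Lörler [12] proved a relaxation time $O(n^2)$ for ECMC with resampling on a harmonic chain of $n$ particles. For spheres in dimension at least two, Monemvassitis, Guillin and Michel [21] proved ergodicity without a rate. Rapid mixing is known for chains that teleport particles [14] or create and delete them [15], but these chains bypass the conservation law.

In this paper we prove that $z=0$ is attained by a local piecewise-deterministic sampler for interacting fluids, including hard disks, at low positive density.

First, we implement the factor field by letting the pointer of the event chain leave the particles and drift backwards through the box. We show that this sampler, combined with local Metropolis moves, decorrelates all symmetric observables in $N\operatorname{polylog}N$ events.

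Second, we give elementary lower bounds for the same targets. They show that the rate is optimal up to logarithms. They also show that it improves on Hamiltonian samplers by a factor $L$, and on reversible local samplers by a factor $L^2$, again up to logarithms.

Section 2 defines the algorithm, Section 3 states the results, and Section 4 discusses their limits. The proofs are in Appendices A–D.

## 2 Event-chain Monte Carlo with a counterflow

### 2.1 Target distribution

Let $\mathbb T=(\mathbb R/L\mathbb Z)^d$ and $N=\rho L^d$. Differences of points of $\mathbb T$ are represented by their shortest images. The target on $\mathbb T^N$ is
$$\pi(dx)\propto e^{-U(x)}dx,\qquad U(x)=\sum_{i<j}V(x_i-x_j).$$
The inverse temperature is absorbed in $V$.

**(A1)** Conditions on $d$ and $V$

1. The dimension satisfies $d\ge2$.
2. The potential $V:\mathbb R^d\to[0,\infty]$ is radial and vanishes for $|r|\ge1$.
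3. Either $V$ is finite and $C^1$, or $V=\infty$ for $|r|<1$ (hard spheres).

### 2.2 Algorithm description

The state is $(x,a,v)$. The direction $v$ belongs to $\{\pm e_1,\dots,\pm e_d\}$. The *pointer* $a$ is either a particle $i\in[N]$, located at $x_i$, or a free point $y\in\mathbb T$. Let $da$ be counting measure on $[N]$ plus Lebesgue measure on $\mathbb T$, with total mass $M=N+L^d$. Write $a\sim a'$ if the two locations are at distance at most one. Put $r_0=8\sqrt d$.

**Algorithm 1** (ECMC with counterflow speed $\alpha$). Run the following in continuous time.

1. *Transport.* If $a=i$, particle $i$ moves with velocity $v$. The pointer passes to particle $j$ at rate $\langle\nabla V(x_i-x_j),v\rangle_+$, or, for hard spheres, when $i$ hits $j$. Such an event is called a *lift*. If $a=y$, the particles rest and $y$ moves with velocity $-\alpha v$.
2. *Pointer moves.* The pointer jumps to $a'$ with intensity $1\{a'\sim a\}\,da'$.
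3. *Metropolis moves.* At rate $1$, choose a particle uniformly and propose a displacement uniform in the ball of radius $r_0$. Accept it with the Metropolis probability.
4. *Refreshment.* At rate $1/N$, resample $v$ uniformly.

### 2.3 Invariance and choice of $\alpha$

Let $\mu$ be the product of $\pi$, $da/M$ and the uniform law of $v$. When the pointer is on a particle, Step 1 is straight ECMC. It is defined for almost every initial state and preserves $\mu$ [5, 20, 21]. When the pointer is free, Step 1 is a translation. Steps 2–4 are reversible for $\mu$.

Thus $\mu$ is invariant, and the generator on $L^2(\mu)$ is $\mathcal A+\mathcal S$. Here $\mathcal A$ generates Step 1, and $\mathcal S$ is bounded and self-adjoint. Write $\partial_{i,v}=\langle v,\nabla_{x_i}\rangle$. Suppose that $g$ is smooth and that $g(x,i,v)=g(x,j,v)$ whenever $|x_i-x_j|\le1$. Then $g$ does not jump at lifts, so it lies in the domain of $\mathcal A$, and
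$$\mathcal Ag(x,i,v)=\partial_{i,v}g(x,i,v),\qquad \mathcal Ag(x,y,v)=-\alpha\langle v,\nabla_yg(x,y,v)\rangle.\tag{1}$$

In equilibrium there are $O(1)$ events per unit time (for lifts, see Lemma 6). Time therefore measures computational cost.

Let $w$ be the mean distance in direction $v$ gained through lifts, per unit time, by a pointer on a particle in equilibrium. The *pressure* is $p=\rho(1+w)$ [20]. For $V\in C^1$ this is the virial formula
$$p=\rho-L^{-d}\,\mathbb E\sum_{i<j}\langle\nabla V(x_i-x_j),v\rangle\langle x_i-x_j,v\rangle .$$
The choice $\alpha=p$ gives the pointer mean velocity zero.

## 3 Convergence to equilibrium

### 3.1 Main result

Call a function *symmetric* if it is invariant under relabelling the particles, the pointer being relabelled with them. Let $P_t$ be the semigroup of Algorithm 1. If the initial law has density $1+\phi$ with respect to $\mu$, the law at time $t$ has density $1+P_t^*\phi$.

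**Theorem 1.** *Assume (A1). There is $\rho_0>0$, depending only on $d$, with the following property. For $0<\rho\le\rho_0$ there is $C=C(d,\rho,V)$ such that, if*
$$|\alpha-p|\le 1/L\qquad\text{and}\qquad C+\log N\le\ell\le L^{1/C},$$
*then every bounded symmetric $\phi$ with $\mu(\phi)=0$ satisfies, for all $t\ge0$,*
$$\|P_t^*\phi\|_{L^2(\mu)}^2\le 2\exp\Big(-\frac{t}{N\ell^C}\Big)\|\phi\|_{L^2(\mu)}^2+e^{-\ell}\|\phi\|_\infty^2 .$$

Symmetrizing the initial density and taking $\ell$ of order $\log(N\beta/\varepsilon)$ gives the following.

**Corollary 2.** *In the same setting, let the initial law have density at most $\beta$ with respect to $\mu$, and let $0<\varepsilon<1/2$. Suppose $\log(N\beta/\varepsilon)\le L^{1/C}$. Then at all times $t\ge N\log^C(N\beta/\varepsilon)$, the law of the unlabelled configuration is within $\varepsilon$ of equilibrium in total variation.*

Some assumption on the start is necessary. If all particles begin in one half of the box, any algorithm must displace them by a total distance of order $NL$.

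### 3.2 Comparison with other local algorithms

For nonzero $k\in(2\pi/L)\mathbb Z^d$, let $h_k(x)=\sum_j e^{\mathrm i\langle k,x_j\rangle}$. Say that a stationary process $(x_t)$ with marginal $\pi$ has *decorrelated* at time $t$ if
$$\operatorname{Re}\mathbb E\big[h_k(x_t)\overline{h_k(x_0)}\big]\le\tfrac12\,\mathbb E|h_k|^2\quad\text{for all }k\neq0.$$

**Proposition 3.** *Assume (A1) and $\rho\le\rho_0$. Then $\mathbb E|h_k|^2\ge N/36$. Any process that has decorrelated at time $t$ satisfies the following.*

1. *It has moved at least $N/72$ particles on average.*
2. *If it is a reversible chain moving one particle by at most $r$ per step, then $t\ge NL^2/(12\pi r)^2$.*
3. *If it is absolutely continuous, with particle velocities that given $x_t$ are centred, uncorrelated and of covariance at most $I$, then $t\ge L/(12\pi)$.*

Part 3 covers molecular dynamics, Hamiltonian Monte Carlo, and the bouncy particle and Zig-Zag samplers. These advance all $N$ particles at a speed of order one, so their cost is at least of order $NL$. By Theorem 1 and the bound $N/36\le\mathbb E|h_k|^2$, Algorithm 1 decorrelates at cost $N\log^CN$.

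### 3.3 Outline of the proof

We use a modified $L^2$ functional in the manner of [10]. Steps 2–4 damp everything except observables $f$ of the coarse-grained density. For such $f$ we need a test function, odd in $v$, whose transport correlates with $f$. It is built from a velocity field $\xi$ on $\mathbb T$.

Appendix B constructs $\xi$ so that its divergence correlates with $f$ while its first derivatives are controlled by $f$. This is a form of the Poincaré–Lions inequality [1, 8], whose usual sharp proof needs convexity. We instead blur the particles on a polylogarithmic scale, borrowing from two-scale and localization methods [9, 13]. The blurred gas interacts weakly, and indistinguishability lets us absorb the non-convex term in Bochner's identity. We then average $\xi$ over clusters, so that the test function does not see collisions.

Appendix C uses the pressure and the dimension. The pointer drifts according to the local stress minus $\alpha$. For $\alpha=p$ this is a centred noise. When $d\ge2$, such a noise is the divergence of a field of polylogarithmic size, as in the matching theorem of [3]. A paraproduct decomposition [6] turns this into the required estimate.

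## 4 Discussion

Theorem 1 shows that a conservation law need not slow down a local sampler, and that a piecewise-deterministic sampler can beat Hamiltonian dynamics by a power of the system size.

It does not cover every case simulated in [19]. Algorithm 1 implements the factor field differently and includes Metropolis moves. The density must be small, although the threshold is independent of $N$ and of the temperature. At such densities non-local moves are also efficient, so the theorem is a statement about what local dynamics can achieve. We have not optimized $\rho_0$ or the power of the logarithm. The extension to the whole fluid phase, and to attractive potentials, remains open.

## Appendix A Equilibrium estimates

### A.1 Notation

The constant $c_d$ depends only on $d$, and $\rho_0$ is chosen small in terms of finitely many such constants. The constant $C$ may depend on $d,\rho,V$. We write
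$$\Lambda\ \text{ for any quantity }\ell^C,\qquad \delta\ \text{ for any quantity }N^Ce^{-\ell/C}.$$
All of these may change from line to line. Note that $L^2\le CN$.

The Euclidean or Hilbert–Schmidt norm is $|\cdot|$. The $L^2$ norm under the relevant probability is $\|\cdot\|$, and that of $L^2(\mathbb T,dy)$ is $\|\cdot\|_{\mathbb T}$. A function on $\mathbb T$ is *band-limited* if its Fourier spectrum lies in $\{|k|\le1\}$. Balls are denoted by $B(y,r)$ and $B_r=B(0,r)$.

*Clusters* are the components of the graph joining particles at distance less than $3$. Let $m=m(x)$ be the largest cluster size. A unit ball contains at most $m$ particles, and adding or moving one particle multiplies $m$ by at most $c_d$. Sobolev embedding on unit cubes gives, for $r\ge1$,
$$\sum_i\sup_{B(x_i,r)}|b|^2+\int_{\mathbb T}\sup_{B(y,r)}|b|^2dy\le Cm\,r^d\|b\|_{H^d(\mathbb T)}^2.\tag{2}$$
For band-limited $b$, the last norm can be replaced by $\|b\|_{\mathbb T}$.

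Let $R=\ell^{C_*}$, where $C_*$ is fixed in Lemma 7. The upper bound on $\ell$ allows us to assume $R\le L/100$. Let $\kappa$ be the probability density on $B_R$ proportional to $\exp(-1/(1-|z/R|^2))$. Take $x\sim\pi$ and independent $\zeta_i\sim\kappa$, and define the *anchors* $Y_i=x_i+\zeta_i$. Their density is proportional to
$$Z(Y)=\int e^{-U(x)}\prod_i\kappa(Y_i-x_i)\,dx .$$

Put $A=2|B_{13}|$. A configuration of anchors is *sparse* if every ball of radius $10R$ contains at most $A\rho R^d$ of them. Let $\mathcal G$ be the set of sparse $Y$ with an anchor in every ball of radius $3R$. Define $\mathcal G_0\subset\mathcal G$ in the same way, with radii $11R$ and $2R$.

### A.2 Conditional distributions

**Lemma 4.** *Let $r_i(y)=\prod_{j\ne i}e^{-V(y-x_j)}$. Parts (i)–(iii) hold under $\pi$, and also under the law of $x$ given any sparse $Y$.*

(i) *Given the other particles, $x_i$ has density at most $2L^{-d}r_i(y)$, respectively $2\kappa(Y_i-y)r_i(y)$.*

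(ii) *$\operatorname{Var}f\le2\sum_i\mathbb E\operatorname{Var}(f\mid x_{-i})$. The same inequality holds for the unconditioned pairs $(x_i,\zeta_i)$.*

(iii) *$\mathbb P(m>n)\le Ne^{-n}$ for integers $n\ge1$.*

(iv) *Adding one or two anchors anywhere to a sparse configuration multiplies $Z$ by a factor in $[1/4,1]$. In particular $Z>0$ on $\mathcal G$.*

*Proof.* In the two cases put
$$c_{ij}=c_dL^{-d},\qquad\text{respectively}\qquad c_{ij}=c_dR^{-d}\,1\{|Y_i-Y_j|\le3R\}.$$
Then $\epsilon:=\max_i\sum_jc_{ij}\le c_d\rho$. Whatever its position, particle $j$ removes mass at most $c_{ij}$ from the reference density $L^{-d}$ or $\kappa(Y_i-\cdot)$ of $x_i$. This gives (i) and (iv).

After enlarging $c_d$, it also shows that $x_j$ changes the conditional law of $x_i$ by at most $c_{ij}$ in total variation. By [28, Theorem 2.1], if the matrix of these influences has spectral radius at most $\epsilon<1$, then $(1-\epsilon)\operatorname{Var}f\le\sum_i\mathbb E\operatorname{Var}(f\mid x_{-i})$. This gives (ii).

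By Cayley's formula, the trees $T$ with $n$ vertices in $[N]$ that contain a given $i$ satisfy
$$\sum_T\prod_{jl\in T}c_{jl}\le\frac{n^{n-2}}{(n-1)!}\epsilon^{n-1}\le(e\epsilon)^{n-1}.\tag{3}$$
Removing leaves one at a time and using (i), all edges of $T$ are shorter than $3$ with probability at most $\prod_Tc_{jl}$. This gives (iii). ∎

### A.3 Rigid vector fields

A vector field $J=(J_1,\dots,J_N)$ is *rigid* if $J_i=J_j$ whenever $|x_i-x_j|<2$. For a weight $w$, write $\operatorname{div}_wJ=\operatorname{div}J+\langle\nabla\log w,J\rangle$.

**Lemma 5.** *For smooth $h$ and $J$, the identities*
$$\mathbb E[h\operatorname{div}_wJ]=-\mathbb E\langle J,\nabla h\rangle,\qquad 
\mathbb E(\operatorname{div}_wJ)^2=\mathbb E\operatorname{tr}\big((\nabla J)^2\big)-\mathbb E\,\nabla^2\log w[J,J]$$
*hold in each of the following cases:*

(a) *under the law of $Y$, with $w=Z$ and $J$ compactly supported in $\{Z>0\}$;*

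(b) *under $\pi$, with $w=1$ and $J$ rigid;*

(c) *under the law of $(x,\zeta)$, with $w=\prod_i\kappa(\zeta_i)$ and the $x$-component of $J$ rigid.*

*Proof.* The flow of a rigid field preserves all distances below $2$, and hence preserves $U$. So the factor $e^{-U}$ contributes nothing when we integrate by parts along $J$. There are no boundary terms in (c), because $\kappa$ vanishes to infinite order. This proves the first identity.

The field $J'=(J\cdot\nabla)J$ satisfies the same assumption as $J$, and
$$\langle J,\nabla\operatorname{div}_wJ\rangle=\operatorname{div}_wJ'-\operatorname{tr}\big((\nabla J)^2\big)+\nabla^2\log w[J,J].$$
Take $h=\operatorname{div}_wJ$ in the first identity. ∎

We now construct rigid fields. Fix a smooth radial function $\theta$ with values in $[0,1]$, equal to $1$ on $B_2$ and to $0$ outside $B_3$. Open each edge $ij$ independently with probability $\theta(x_i-x_j)$. Let $K_{ij}(x)$ be the expectation of $1\{j\in\mathcal C_i\}/|\mathcal C_i|$, where $\mathcal C_i$ is the open component of $i$.

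The matrix $K$ is smooth, symmetric and stochastic. Its rows $i$ and $j$ agree if $|x_i-x_j|\le2$. Moreover $|\nabla_{x_l}K_{ij}|\le Cm$, and $K_{ij}$ and this derivative vanish unless their indices all lie in one cluster.

For a function $b(y;x)$ that is band-limited in $y$, put
$$(Kb)_i=\sum_jK_{ij}\,b(x_j;x),\qquad |b|_1^2=\|\nabla_yb\|_{\mathbb T}^2+\|\nabla_xb\|_{\mathbb T}^2 .$$
Since $\sum_j\nabla K_{ij}=0$, derivatives of $K$ act only on differences of $b$ within a cluster. So (2) gives
$$|\nabla(Kb)|\le Cm^C|b|_1,\qquad \sum_i\sup_{y\in B(x_i,r)}|(Kb)_i-b(y)|^2\le C(m+r)^C\|\nabla_yb\|_{\mathbb T}^2.\tag{4}$$

### A.4 The stress

For a direction $v$, define
$$s_i=K_{ii}\,v+\sum_j(\partial_{i,v}K_{ij})(x_j-x_i).$$
This vector depends only on the cluster of $i$, and $|s_i|\le Cm^3$. If $b$ does not depend on $x$, Taylor's formula gives
$$\big|\partial_{i,v}(Kb)_i-\langle s_i,\nabla b(x_i)\rangle\big|\le Cm^C\sup_{B(x_i,3m)}|\nabla^2b|.\tag{5}$$

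**Lemma 6.** *In equilibrium, lifts occur at rate $O(1)$. Moreover $|\rho\,\mathbb Es_1-pv|\le1/L$.*

*Proof.* Given that particle $1$ is active, the equilibrium flux of lifts from $1$ to $2$ is obtained from $\pi$ by replacing the factor $e^{-V(x_1-x_2)}$ with $\langle-\nabla e^{-V},v\rangle_+(x_1-x_2)$. For hard spheres this gradient is a surface measure. The flux is therefore dominated by
$$4L^{-2d}\,|\nabla e^{-V}|(x_1-x_2)\,dx_1dx_2$$
times the Gibbs law of $N-2$ particles. So the total lift rate is $O(1)$. By Lemma 4(iii), lifts with $m>L/12$ have exponentially small rate in $L$.

Let $\tau:\mathbb T\to\mathbb R^d$ be smooth, with $\tau(r)=r$ on $B_{L/4}$ and $|\nabla\tau|\le C$. Put $b_i=\sum_jK_{ij}\tau(x_j-x_i)$. If $m\le L/12$, then $\partial_{i,v}b_i=s_i-v$, and at a lift from $i$ to $j$ we have $b_j-b_i=x_i-x_j$.

In stationary straight ECMC, the mean rate of change of $b_a$ is zero. Hence $\mathbb E\langle s_1,v\rangle=1+w$, up to an exponentially small error. The other components of $\mathbb Es_1$ vanish by reflection symmetry. ∎

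Define
$$q(z)=L^{-d}\sum_{0<|k|\le2}\frac{-\mathrm ik}{|k|^2}e^{\mathrm i\langle k,z\rangle},\qquad \Theta(y)=\sum_is_i\otimes q(x_i-y),$$
$$\Sigma(x)=\max_v\Big(\sup_y|\Theta(y)|+L^{1-d}\Big|\sum_is_i-\alpha L^dv\Big|\Big).$$
Because $d\ge2$, we have $\|q\|_{H^d}^2\le C\log L$. We always have $\Sigma\le N^C$.

**Lemma 7.** *If $C_*$ is large enough, then with probability at least $1-\delta$ we have $Y\in\mathcal G_0$ and $\Sigma\le\Lambda$.*

*Proof.* Let $h$ be the centred version of $\sum_it_ib(x_i)$, where $b$ is deterministic and $t_i$ is either $1$ or a component of $s_i$. Let $\Gamma(x)$ be the sum over $l$ of the mean squared change in $h$ when $x_l$ is resampled from its conditional law. Only terms in the old and new clusters of $l$ change. So Lemma 4(i) and (2) give $\Gamma\le Cm^C\|b\|_{H^d}^2$.

Following [2], apply Lemma 4(ii) to $|h|^{n/2}$, for $n\ge4$. Reversibility of the resampling and Hölder's inequality give
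$$\|h\|_{L^n}^n\le\|h\|_{L^{n/2}}^n+n^2\|h\|_{L^n}^{n-2}\|\Gamma\|_{L^{n/2}} .$$
Hence $\|h\|_{L^n}^2\le\|h\|_{L^{n/2}}^2+n^2\|\Gamma\|_{L^{n/2}}$. Iterate over powers of two up to $n\in[\ell,2\ell)$, and use Lemma 4(iii) and Markov's inequality. We obtain
$$\mathbb P\big(|h|>\ell^{C_1}\|b\|_{H^d}\big)\le e^{-\ell},$$
with $C_1$ independent of $R$.

Take $b$ to be a component of $q(\cdot-y)$, and note that $\mathbb E\Theta(y)=0$ by translation invariance. A union bound over a net of mesh $N^{-C}$ gives $\sup|\Theta|\le\Lambda$. Next take $b=1$, whose norm is $L^{d/2}\le L^{d-1}$. Lemma 6 and $|\alpha-p|\le1/L$ then bound the second part of $\Sigma$.

Finally take $t_i=1$ and let $b$ be a smooth bump of width comparable to $R$. The mean of the sum is of order $\rho R^d$, and the deviation is at most $C\ell^{C_1}R^{d/2}$. For large $C_*$, a union bound shows that every ball of radius $R$ contains a particle, and every ball of radius $12R$ contains at most $A\rho R^d$. This implies $Y\in\mathcal G_0$. ∎

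### A.5 Metropolis moves

Let $\mathcal H$ be the Dirichlet form of the process in which *each* particle attempts the move of Step 3 at rate one.

**Lemma 8.** (i) *For symmetric $f\in L^2(\pi)$, we have $\mathbb E[1_{\mathcal G}(Y)\operatorname{Var}(f\mid Y)]\le\Lambda\mathcal H(f)$.*

(ii) *For smooth $h(Y)$, we have $\mathcal H(\mathbb E[h\mid x])\le\Lambda\,\mathbb E|\nabla h|^2$.*

*Proof.* (i) We use a moving-particle argument, as for Kawasaki dynamics [18]. Let $\nu_n$ be the measure $e^{-U}dx/n!$ on unlabelled configurations of $n$ points. Divide all $\nu_n$ by the same constant so that $\nu_N=\pi$. With $r(y)=\prod_{z\in\eta}e^{-V(y-z)}\le1$, put
$$I(D)=\int\nu_{N-1}(d\eta)\iint1_D\;r(y)r(y')\big(f(\eta+y)-f(\eta+y')\big)^2dy\,dy'.$$
Since $r(y)r(y')\le\min(r(y),r(y'))$, we have $I(|y-y'|\le r_0)\le C\mathcal H(f)$.

By Lemma 4(i)–(ii), the quantity to be estimated is at most $CI(D)$. Here $D$ requires that $|y-y'|\le2R$, and that $\eta+y$ has at most $A\rho R^d$ points in each ball of radius $9R$. It remains to treat $|y-y'|>r_0$. Then $V(y-y')=0$, so with $\omega=\eta+y+y'$ this contribution is
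$$\int\nu_{N+1}(d\omega)\sum_{y,y'\in\omega}1_{D}\,1\{|y-y'|>r_0\}\,\big(f(\omega-y)-f(\omega-y')\big)^2.$$

Tile $\mathbb T$ by cubes of side in $[3,4]$. Call $z,z'\in\omega$ *linked* if their cubes are joined by a chain of at most $c_dR$ face-adjacent cubes whose intermediate cubes contain no point of $\omega$. Join $y$ to $y'$ by a monotone chain of cubes. Choose a point of $\omega$ in each nonempty cube, with $y$ and $y'$ at the ends. Consecutive chosen points are linked.

By the density bound in $D$, each linked pair is used by at most $\Lambda$ pairs $(y,y')$. Cauchy–Schwarz and $e^{-V(z-z')}\le1$ therefore bound the last display by $\Lambda I(\text{linked})$.

For linked $z,z'$, move a single particle from $z$ to $z'$ through uniform points of the central unit cubes of the intermediate cubes. At these points $r=1$, and each step has length at most $r_0$. Apply Cauchy–Schwarz along the path. For each step, the unused endpoints range over a volume at most $\Lambda$. Thus $I(\text{linked})\le\Lambda I(|y-y'|\le r_0)$.

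(ii) A move of particle $i$ shifts the law of $Y_i$ by at most $1/2$ in total variation. For two such laws, the squared difference of the means of a function is at most four times the sum of its variances. Since $-\nabla^2\log\kappa\succeq R^{-2}I$, each law satisfies a Poincaré inequality with constant $R^2$. So a move $x\to x'$ changes $\mathbb E[h\mid x]$ by a quantity whose square is at most
$$4R^2\big(\mathbb E[|\nabla_ih|^2\mid x]+\mathbb E[|\nabla_ih|^2\mid x']\big).$$
Integrate against the symmetric Metropolis flux and sum over $i$. ∎

## Appendix B A velocity field for each observable

### B.1 The Hessian of the blurred gas

For a vector field $W(Y)$, put
$$\mathcal P(W)=\sum_{i,j:\,|Y_i-Y_j|\le8R}|W_i-W_j|^2 .$$
Call $W$ *equivariant* if permuting the anchors permutes its components in the same way.

**Lemma 9.** *If $W$ is smooth, equivariant and supported in $\mathcal G$, then*
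$$\mathbb E\,\mathcal P(W)\le c_d\,\rho R^{d+2}\,\mathbb E|\nabla W|^2,\qquad \mathbb E\big|\nabla^2\log Z[W,W]\big|\le\tfrac12\mathbb E|\nabla W|^2 .$$

*Proof.* Fix $i,j$ and the other anchors. We may assume that the latter are sparse, since otherwise $W=0$. By Lemma 4(iv), the conditional density of $(Y_i,Y_j)$ is constant up to a factor four.

Write $Y_i=c+r$ and $Y_j=c-r$. By equivariance, $W_i-W_j$ is odd in $r$. The Poincaré inequality on $\{|r|\le4R\}$ thus gives
$$\mathbb E\big[1_{|Y_i-Y_j|\le8R}|W_i-W_j|^2\big]\le c_dR^2\,\mathbb E\Big[1_{|Y_i-Y_j|\le8R}\sum_{l,l'\in\{i,j\}}|\nabla_lW_{l'}|^2\Big].$$
On $\mathcal G$, each $i$ has at most $A\rho R^d$ partners $j$. Summing gives the first claim.

For the second claim we use a canonical cluster expansion, as in [25]. With $\mathsf f_{ij}=e^{-V(x_i-x_j)}-1$, we have $Z=\sum\prod z_S$. The sum is over families of disjoint sets $S\subset[N]$ with $|S|\ge2$, and
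$$z_S(Y)=\int\prod_{i\in S}\kappa(Y_i-x_i)\sum_{G\text{ connected on }S}\ \prod_{ij\in G}\mathsf f_{ij}\;dx_S .$$
For $V\ge0$, Penrose's inequality [23] bounds the modulus of the inner sum by $\sum_T\prod_T|\mathsf f_{ij}|$, where $T$ runs over spanning trees of $S$.

Fix $Y\in\mathcal G$, and let $\partial$ denote differentiation in the constant direction $W(Y)$. The function $z_S$ is translation invariant, so we may subtract $W_{\min S}$ from every $W_i$. Also $\kappa$, $R|\nabla\kappa|$ and $R^2|\nabla^2\kappa|$ are at most $c_dR^{-d}1_{B_R}$. With the $c_{ij}$ of Lemma 4, it follows that for $n=0,1,2$,
$$|\partial^nz_S|\le D_S^n\,w_S,\qquad w_S=\sum_T\prod_{ij\in T}c_{ij},\qquad D_S=R^{-1}\sum_{i\in S}|W_i-W_{\min S}| .$$
The same bounds hold in a neighbourhood of $Y$.

By (3), for small $\rho$ the Kotecký–Preiss condition $\sum_{S':S'\cap S\ne\emptyset}2w_{S'}e^{|S'|}\le|S|$ holds. Under this condition, [26, Theorem 1] gives an absolutely convergent expansion
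$$\log Z=\sum_{n\ge1}\sum_{S_1,\dots,S_n}\varphi_n(S_1,\dots,S_n)\prod_lz_{S_l}.$$
Its coefficients are symmetric, do not depend on $Y$, and satisfy
$$\sum_{n\ge1}n\sum_{S_2,\dots,S_n}|\varphi_n(S,S_2,\dots,S_n)|\prod_{l\ge2}2w_{S_l}\le e^{|S|}.$$
Differentiate twice, using $(\sum_lD_{S_l})^2\le n\sum_lD_{S_l}^2$ and $n\le2^{n-1}$. This gives
$$|\partial^2\log Z|\le\sum_Sw_SD_S^2\,e^{|S|}.$$

For every spanning tree $T$ of $S$, we have $D_S^2\le R^{-2}|S|^3\sum_{ij\in T}|W_i-W_j|^2$. Cut $T$ at the edge $ij$, and sum over the two remaining trees by (3). We obtain
$$|\partial^2\log Z|\le c_dR^{-2}\sum_{i,j}c_{ij}|W_i-W_j|^2\le c_dR^{-d-2}\mathcal P(W).$$
The first claim completes the proof, once $c_d\rho\le1/2$. ∎

### B.2 The Poisson equation

Let $f\in L^2(\pi)$ be symmetric with mean zero, and put $F(Y)=\mathbb E[f\mid Y]$. For $\lambda>0$, let $u$ solve
$$\lambda\mathbb E[uh]+\mathbb E\langle\nabla u,\nabla h\rangle=\mathbb E[Fh]\qquad\text{for all smooth }h(Y),\tag{6}$$
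in the closure of the smooth functions for this quadratic form. The form is closable because $Z$ is continuous, and its closure is a Dirichlet form. Hence $u$ is symmetric and centred, and
$$\|u\|\le\|F\|/\lambda,\qquad \|u\|_\infty\le\|F\|_\infty/\lambda,\qquad \mathbb E|\nabla u|^2\le\|F\|\,\|u\|.$$
On $\{Z>0\}$, the functions $F$ and $u$ are smooth, and $\operatorname{div}_Z\nabla u=\lambda u-F$.

Let $\chi(Y)\in[0,1]$ be smooth and symmetric with $|\nabla\chi|\le C$. Choose it equal to $1$ within Euclidean distance $2$ of $\mathcal G_0$, and to $0$ beyond distance $3$. Then $W=\chi\nabla u$ is equivariant and supported in the interior of $\mathcal G$.

**Lemma 10.** *For a suitable $\lambda=1/(CL^2)$ and all such $f$ with $|f|\le1$,*
$$\mathbb E[F\operatorname{div}_ZW]\le-\tfrac12\|F\|^2+\delta,\qquad \mathbb E|\nabla W|^2\le16\|F\|^2+\delta .$$

*Proof.* Apply Lemma 4(ii) to $u$, with the pairs $(x_i,\zeta_i)$. Given the other pairs, $Y_i$ has density at most $2L^{-d}$. If $Y_{-i}$ is sparse, then by Lemma 4(iv) the density of $Y_i$ given $Y_{-i}$ is at least $L^{-d}/4$. The Poincaré inequality on $\mathbb T$ and Lemma 7 therefore give
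$$\|u\|^2\le C_2L^2\,\mathbb E|\nabla u|^2+\delta\|u\|_\infty^2 .$$
With $\lambda=1/(2C_2L^2)$, it follows that $\lambda\|u\|\le\frac12\|F\|+\delta$.

Let $\vartheta\in[0,1]$ be smooth with $|\nabla\vartheta|\le C$, equal to $0$ on $\mathcal G_0$ and to $1$ beyond distance $1$ from $\mathcal G_0$. Testing (6) with $\vartheta^2u$ gives
$$\mathbb E[\vartheta^2|\nabla u|^2]\le C\lambda^{-2}\,\mathbb P(Y\notin\mathcal G_0)\le\delta.$$
In particular $\mathbb E[|\nabla\chi|^2|\nabla u|^2]\le\delta$. Since
$$\operatorname{div}_ZW=\chi(\lambda u-F)+\langle\nabla\chi,\nabla u\rangle,$$
we obtain the first claim, and also $\mathbb E(\operatorname{div}_ZW)^2\le8\|F\|^2+\delta$.

The matrix $\nabla^2u$ is symmetric, so $\operatorname{tr}((\nabla W)^2)\ge|\nabla W|^2-|\nabla\chi|^2|\nabla u|^2$. Lemmas 5(a) and 9 now give $\frac12\mathbb E|\nabla W|^2\le8\|F\|^2+\delta$. ∎

### B.3 From anchors to particles

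**Proposition 11.** *There is a linear map $f\mapsto\xi$ to smooth vector fields $\xi(y;x)\in\mathbb R^d$, band-limited in $y$ and symmetric in $x$, such that for each fixed exponent $n$:*

(i) $\mathbb E[m^n\|\xi\|_{\mathbb T}^2]\le\Lambda\,\mathbb E|\nabla u|^2\le\Lambda L^2\|F\|^2$.

*If moreover $|f|\le1$, then*

(ii) $\mathbb E[m^n|\xi|_1^2]+\int_{\mathbb T}\mathcal H(\xi(y;\cdot))\,dy\le\Lambda\|F\|^2+\delta$;

(iii) $\mathbb E[f\operatorname{div}K\xi]\le-\frac14\|F\|^2+\Lambda\mathcal H(f)+\delta$.

*Proof.* Let $\psi\in[0,1]$ be smooth, equal to $1$ on $B_{3R}$ and supported in $B_{4R}$, with $|\nabla\psi|\le1$. For $Y\in\mathcal G$ put
$$\xi^0(y;Y)=\frac{\sum_j\psi(y-Y_j)W_j(Y)}{\sum_j\psi(y-Y_j)},$$
and put $\xi^0=0$ otherwise. The denominator is at least one and has at most $\Lambda$ nonzero terms. The weights sum to one, so their derivatives act only on the differences appearing in $\mathcal P(W)$. With $X=\mathcal P(W)+|\nabla W|^2$, we get $\|\xi^0\|_{\mathbb T}^2\le\Lambda|W|^2$ and
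$$\|\nabla_y\xi^0\|_{\mathbb T}^2+\|\nabla_Y\xi^0\|_{\mathbb T}^2+\sum_j\int_{B(Y_j,1)}|W_j-\xi^0|^2dy\le\Lambda X.$$

Let $\tilde\xi$ be the Fourier projection of $\xi^0$ onto $\{|k|\le1\}$. Then $\|\xi^0-\tilde\xi\|_{\mathbb T}\le\|\nabla_y\xi^0\|_{\mathbb T}$. Inequality (2) holds for the anchors with $\Lambda$ in place of $m$. Hence
$$\|\nabla_y\tilde\xi\|_{\mathbb T}^2+\|\nabla_Y\tilde\xi\|_{\mathbb T}^2+\sum_j|W_j-\tilde\xi(Y_j)|^2\le\Lambda X.\tag{7}$$
If $|f|\le1$, Lemmas 9 and 10 give $\mathbb EX\le\Lambda\|F\|^2+\delta$.

Define $\xi(y;x)=\mathbb E[\tilde\xi(y;Y)\mid x]$, so that $\nabla_x\xi=\mathbb E[\nabla_Y\tilde\xi\mid x]$. On $\mathcal G$ we have $\mathbb E[m^n\mid Y]\le\Lambda$ by Lemma 4(iii). Jensen's inequality and Lemma 8(ii) give (i) and (ii).

For (iii), put $\Xi_i=\sum_jK_{ij}(x)\tilde\xi(x_j;Y)$. In the variables $(x,\zeta)$, consider the field $J=(\Xi,W-\Xi)$. It moves $x$ by $\Xi$ and $Y$ by $W$. Let $D=\operatorname{div}_wJ$, as in Lemma 5(c). Testing with functions of $x$, and then with functions of $Y$, gives
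$$\mathbb E[D\mid x]=\operatorname{div}K\xi,\qquad \mathbb E[D\mid Y]=\operatorname{div}_ZW .$$

By (4) and (7), $|\nabla J|^2+|W-\Xi|^2\le\Lambda m^CX$. Put $t_i=(1-|\zeta_i/R|^2)^{-1}$, so that $|\nabla^2\log\kappa(\zeta_i)|\le Ct_i^3$. Given $Y\in\mathcal G$, each $t_i$ has exponential tails by Lemma 4(i). So any fixed conditional moment of $\max_it_i$ is at most $\Lambda$. Lemma 5(c) now gives
$$\|D\|^2\le\Lambda\,\mathbb EX\le\Lambda\|F\|^2+\delta.$$

By Lemmas 7 and 8(i),
$$\|f-F\|^2\le\Lambda\mathcal H(f)+\delta.\tag{8}$$
Finally,
$$\mathbb E[f\operatorname{div}K\xi]=\mathbb E[fD]=\mathbb E[F\operatorname{div}_ZW]+\mathbb E[(f-F)D].$$
Lemma 10 and Young's inequality give (iii). ∎

## Appendix C Proof of Theorem 1

### C.1 The Dirichlet form

Let $\phi$ be symmetric, with $|\phi|\le1$ and $\mu(\phi)=0$. Let $f(x)$ be its average over $(a,v)$, and let $\Pi$ denote averaging over $v$. Put
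$$Q(x,v)=\iint_{a\sim a'}\big(\phi(x,a,v)-\phi(x,a',v)\big)^2da\,da' .$$
The Dirichlet form $\mathcal D(\phi)=-\langle\phi,\mathcal S\phi\rangle$ is
$$\mathcal D(\phi)=\frac{\mathbb EQ}{2M}+\frac1N\operatorname{avg}_{a,v}\mathcal H\big(\phi(\cdot,a,v)\big)+\frac1N\|\phi-\Pi\phi\|^2.\tag{9}$$
By convexity, $\mathcal H(f)\le N\mathcal D(\phi)$.

Fix $(x,v)$, and restrict $\phi$ to free pointers $y\in\mathbb T$. Let $\bar\phi$ be its mean, and let $\varphi$ be its part with frequencies $0<|k|\le1$. For a function $b$ on $\mathbb T$, define $\hat b$ on all pointers by $\hat b(i)=(Kb)_i$ and $\hat b(y)=b(y)$. Write
$$\phi=\bar\phi+\hat\varphi+\phi'.$$

The part of $Q$ with both pointers free has Fourier symbol at least $c\min(1,|k|^2)$. It therefore controls $\|\nabla\varphi\|_{\mathbb T}$ and $\|\phi'\|_{\mathbb T}$. Comparing $\phi(i)$ with $\phi(y)$ for $y\in B(x_i,1)$, and using (4), we get
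$$\|\nabla\varphi\|_{\mathbb T}^2\le CQ,\qquad \int\phi'^2\,da\le Cm^CQ.\tag{10}$$
In particular $\int(\phi-\bar\phi)^2da\le Cm^CL^2Q$. Lemma 4(iii), the bound $Q\le N^C$ and (9) give
$$\|\phi-f\|^2\le\Lambda N\mathcal D(\phi)+\delta.\tag{11}$$
Together with (8), this yields
$$\|\phi\|^2\le\|F\|^2+\Lambda N\mathcal D(\phi)+\delta.\tag{12}$$

### C.2 The test function

Let $\xi$ be the field associated with $f$ by Proposition 11. Define
$$g(x,i,v)=M\langle v,(K\xi)_i\rangle,\qquad g(x,y,v)=M\langle v,\xi(y;x)\rangle .$$
This function is odd in $v$, and (1) applies to it. By (2) and Proposition 11(i),
$$\|g\|^2\le\Lambda N\,\mathbb E|\nabla u|^2\le\Lambda NL^2\|F\|^2.\tag{13}$$
We claim that
$$\mathcal D(g)\le\Lambda N\|F\|^2+\delta.\tag{14}$$

By (4), the first term of (9) is at most $CM\,\mathbb E[m^C|\xi|_1^2]$. The third is at most $\Lambda L^2\|F\|^2$, by (13).

For the second term, consider a Metropolis move $x\to x'$. Replace $\xi(\cdot;x')$ by $\xi(\cdot;x)$, and then use (4). This gives
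$$\sum_i|(K\xi)_i(x')-(K\xi)_i(x)|^2\le CN\|\xi(\cdot;x')-\xi(\cdot;x)\|_{\mathbb T}^2+Cm^C|\xi|_1^2 .$$
So the second term is at most $CM\big(\int\mathcal H(\xi(y;\cdot))\,dy+\mathbb E[m^C|\xi|_1^2]\big)$. Proposition 11(ii) now gives (14).

**Lemma 12.** *We have*
$$\Big|\langle\phi,\mathcal Ag\rangle-\frac1d\,\mathbb E[f\operatorname{div}K\xi]\Big|\le\big(\Lambda\sqrt{N\mathcal D(\phi)}+\delta\big)\,\mathbb E[m^C|\xi|_1^2]^{1/2}.$$

*Proof.* In this proof $\|\cdot\|$ denotes the norm of $L^2(\mathbb T)$, and $\mathbb E$ averages over $(x,v)$. Put $\xi_v=\langle v,\xi\rangle$. For a function $h$ of the pointer and a scalar function $b(y;x)$, let
$$\mathcal R(h,b)=\sum_ih(i)\,\partial_{i,v}(Kb)_i-\alpha\int_{\mathbb T}h\,\langle v,\nabla_yb\rangle\,dy .$$
By (1), $\langle\phi,\mathcal Ag\rangle=\mathbb E\mathcal R(\phi,\xi_v)$. We treat $\bar\phi$, $\phi'$ and $\hat\varphi$ in turn.

*Step 1: the terms $\bar\phi$ and $\phi'$.* The quantity $\mathcal R(1,\xi_v)$ is the divergence of the rigid field $v\,K\xi_v$. Its average over $v$ is $d^{-1}\operatorname{div}K\xi$. By Lemma 5(b) and (4), its second moment is at most $C\,\mathbb E[m^C|\xi|_1^2]$. By Jensen's inequality and (11), $\mathbb E(\bar\phi-f)^2\le\Lambda N\mathcal D(\phi)+\delta$. So $\bar\phi$ contributes the main term plus an admissible error.

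By (4) and (10), $|\mathcal R(\phi',\xi_v)|\le Cm^CQ^{1/2}|\xi|_1$. This is admissible because $\mathbb EQ\le CN\mathcal D(\phi)$.

*Step 2: a deterministic estimate.* Let $b_1,b_2$ be band-limited, with $\int b_1=0$. Define $\mathcal B(b_1,b_2)$ as $\mathcal R(\hat b_1,b_2)$ with any dependence of $b_2$ on $x$ frozen, so that it is not differentiated. We claim that
$$|\mathcal B(b_1,b_2)|\le C(\Sigma+m^C)\big(\|\nabla b_1\|\|\nabla b_2\|+\|b_1\|\|\nabla^2b_2\|\big).\tag{15}$$

Put $G=b_1\nabla b_2$, and let $\bar G$ be its mean. By (2), (4) and (5), up to an error allowed in (15), $\mathcal B(b_1,b_2)$ equals
$$\sum_i\langle s_i,G(x_i)\rangle-\alpha L^d\langle v,\bar G\rangle .$$
The spectrum of $G$ lies in $\{|k|\le2\}$. Hence $G(z)=\bar G+\int\nabla G(y)\,q(z-y)\,dy$. The last display therefore equals
$$\Big\langle\sum_is_i-\alpha L^dv,\ \bar G\Big\rangle+\int\langle\nabla G(y),\Theta(y)\rangle\,dy .$$
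Since $\int b_1=0$, we have $|\bar G|\le L^{1-d}\|\nabla b_1\|\|\nabla b_2\|$. The definition of $\Sigma$ and Cauchy–Schwarz give (15).

*Step 3: frequency decomposition.* Write $\varphi=\sum_\omega\varphi_\omega$. Here $\omega$ runs over the $O(\log L)$ dyadic numbers in $[2\pi/L,1]$, and $\varphi_\omega$ has frequencies $\omega/2<|k|\le\omega$. Fix $\omega$, and split $\xi_v=\xi^-+\xi^+$ into the frequencies $|k|\le\omega$ and $|k|>\omega$. There are at most $C(\omega L)^d$ frequencies with $|k|\le\omega$.

For the low frequencies,
$$\mathcal R(\hat\varphi_\omega,\xi^-)=\mathcal B(\varphi_\omega,\xi^-)+\sum_i(K\varphi_\omega)_i\sum_jK_{ij}\,(\partial_{i,v}\xi^-)(x_j;x),$$
where the last derivative acts only on the second argument. We have $\|\varphi_\omega\|\le2\omega^{-1}\|\nabla\varphi_\omega\|$ and $\|\nabla_y^2\xi^-\|\le\omega\|\nabla_y\xi\|$. So by (15), the first term is at most $C(\Sigma+m^C)\|\nabla\varphi_\omega\|\,|\xi|_1$.

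Next, $\sup_y|\partial_{i,v}\xi^-|\le C\omega^{d/2}\|\nabla_{x_i}\xi\|$. By Cauchy–Schwarz over $i$, the second term is at most
$$Cm^C\omega^{d/2-1}\|\nabla\varphi_\omega\|\,|\xi|_1 .$$
Here $\omega^{d/2-1}\le1$ because $d\ge2$.

For the high frequencies, expand $\varphi_\omega=\sum_k\gamma_k(x,v)\,b_k$. The $b_k$ are deterministic sines and cosines with $\|\nabla b_k\|=1$, so that $\sum_k\gamma_k^2=\|\nabla\varphi_\omega\|^2$. Let $J_k$ be the rigid field with components $v\,(Kb_k)_i(K\xi^+)_i$. The product rule and integration by parts on $\mathbb T$ give
$$\mathcal R(\hat\varphi_\omega,\xi^+)=\sum_k\gamma_k\operatorname{div}J_k-\mathcal B(\xi^+,\varphi_\omega).$$
We have $\|\xi^+\|\le\omega^{-1}\|\nabla_y\xi\|$ and $\|\nabla^2\varphi_\omega\|\le\omega\|\nabla\varphi_\omega\|$. So (15) again bounds the $\mathcal B$ term by $C(\Sigma+m^C)\|\nabla\varphi_\omega\|\,|\xi|_1$.

Also $\sup|b_k|\le CL^{-d/2}\omega^{-1}$ and $\sup|\nabla b_k|\le CL^{-d/2}$. Therefore (4) gives $|\nabla J_k|^2\le Cm^CL^{-d}\omega^{-2}|\xi|_1^2$. By Lemma 5(b),
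$$\sum_k\mathbb E(\operatorname{div}J_k)^2\le C\omega^{d-2}\,\mathbb E[m^C|\xi|_1^2]\le C\,\mathbb E[m^C|\xi|_1^2].$$

Now take expectations, apply Cauchy–Schwarz and (10), and sum over $\omega$. On the event $\{\Sigma>\Lambda\}$, use Lemma 7 and the bounds $\Sigma,Q\le N^C$. This proves the lemma. ∎

### C.3 Conclusion

Let $\phi_0$ be symmetric and centred, with $|\phi_0|\le1$. After replacing it by a short time average, we may assume that it lies in the domain of the adjoint generator. The resulting estimate then passes to the limit.

The function $\phi_t=P_t^*\phi_0$ is symmetric, bounded by one, and $C^1$ in $t$ with values in $L^2(\mu)$. Since $\mathcal A^*$ is dissipative,
$$\frac d{dt}\|\phi_t\|^2\le-2\mathcal D(\phi_t).\tag{16}$$
Let $f_t,F_t,u_t,g_t$ be the objects associated with $\phi_t$. They depend linearly and boundedly on $\phi_t$. So $\Phi(t)=\langle\phi_t,g_t\rangle$ satisfies
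$$\Phi'=\langle\phi,\mathcal Ag\rangle+\langle\phi,\mathcal Sg\rangle+\langle\phi,\dot g\rangle.\tag{17}$$

We first bound the last term. For smooth $h(Y)$ put $\bar h=\mathbb E[h\mid x]$, so that $\mathbb E[\dot Fh]=\langle\phi,(\mathcal A+\mathcal S)\bar h\rangle$. The function $\mathcal A\bar h$ is odd in $v$, and its squared norm is at most $M^{-1}\mathbb E|\nabla h|^2$. By Lemma 8(ii), $\mathcal D(\bar h)\le\Lambda\,\mathbb E|\nabla h|^2$. Hence (9) gives
$$|\mathbb E[\dot Fh]|\le\Lambda\,\mathcal D(\phi)^{1/2}\big(\mathbb E|\nabla h|^2\big)^{1/2}.$$
Differentiate (6) in time and let $h$ approach $\dot u$. This gives $\mathbb E|\nabla\dot u|^2\le\Lambda\mathcal D(\phi)$. The first bound in (13) holds for all $f\in L^2(\pi)$ that are symmetric and centred, so $\|\dot g\|^2\le\Lambda N\mathcal D(\phi)$. Since $\dot g$ is odd in $v$,
$$|\langle\phi,\dot g\rangle|\le\|\phi-\Pi\phi\|\,\|\dot g\|\le\Lambda N\mathcal D(\phi).$$

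For the first term of (17), use Lemma 12 and Proposition 11(ii)–(iii). For the second, use $|\langle\phi,\mathcal Sg\rangle|\le\mathcal D(\phi)^{1/2}\mathcal D(g)^{1/2}$ and (14). Young's inequality then gives
$$\Phi'\le-\frac1{8d}\|F\|^2+\Lambda N\mathcal D(\phi)+\delta .$$
Combining this with (12),
$$\|\phi_t\|^2\le-8d\,\Phi'(t)+\Lambda N\mathcal D(\phi_t)+\delta .$$

By (13) and $L^2\le CN$, we have $|\Phi(t)|\le\Lambda N\|\phi_t\|^2$. Integrate over $[0,T]$, using (16) and the monotonicity of $\|\phi_t\|$:
$$T\|\phi_T\|^2\le\Lambda N\|\phi_0\|^2+T\delta .$$
With $T=2\Lambda N$ this reads $\|\phi_T\|^2\le\frac12\|\phi_0\|^2+\delta$. The bound $|\phi_t|\le1$ persists, so we may iterate:
$$\|\phi_{nT}\|^2\le2^{-n}\|\phi_0\|^2+2\delta .$$

Finally, run the argument with $\ell$ replaced by a sufficiently large constant multiple of itself. Since $\ell\ge\log N$, this makes $2\delta\le e^{-\ell}$. Enlarging $C$ proves Theorem 1. ∎

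## Appendix D Proof of Proposition 3

Let $h=h_k$, which has mean zero, and put $h^\sharp=\sum_i(h-\mathbb E[h\mid x_{-i}])$. The conditional law of $x_i$ is within $c_d\rho$ of uniform in total variation. Hence
$$\mathbb E[\,\overline h\,h^\sharp]=\sum_i\mathbb E\operatorname{Var}(h\mid x_{-i})\ge N/2.$$
By the influence bound in the proof of Lemma 4, moving one particle changes $h^\sharp$ by at most $2+c_d\rho\le3$. Lemma 4(ii) gives $\|h^\sharp\|^2\le9N$. By Cauchy–Schwarz, $\|h\|^2\ge N/36$.

Put $\Delta_k(t)=h_k(x_t)-h_k(x_0)$. If the process has decorrelated at time $t$, then $\mathbb E|\Delta_k(t)|^2\ge N/36$ for every $k\ne0$.

1. Average $|\Delta_k(t)|^2$ over $k$ in growing cubes. The limit is the number of points in the symmetric difference of the two configurations. This is at most twice the number of particles moved.

2. Take $|k|=2\pi/L$. For a reversible chain, the spectral theorem gives $\mathbb E|\Delta_k(t)|^2\le t\,\mathbb E|\Delta_k(1)|^2\le t\,r^2|k|^2$.

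3. With the same $k$, the assumption on the velocities gives $\|\frac d{ds}h_k(x_s)\|\le|k|\sqrt N$. So $\|\Delta_k(t)\|\le t|k|\sqrt N$. ∎

## References

[1] D. Albritton, S. Armstrong, J.-C. Mourrat and M. Novack. Variational methods for the kinetic Fokker–Planck equation. *Anal. PDE* 17, 2024.

[2] S. Aida and D. Stroock. Moment estimates derived from Poincaré and logarithmic Sobolev inequalities. *Math. Res. Lett.* 1, 1994.

[3] M. Ajtai, J. Komlós and G. Tusnády. On optimal matchings. *Combinatorica* 4, 1984.

[4] C. Andrieu, A. Durmus, N. Nüsken and J. Roussel. Hypocoercivity of piecewise deterministic Markov process-Monte Carlo. *Ann. Appl. Probab.* 31, 2021.

[5] E. P. Bernard, W. Krauth and D. B. Wilson. Event-chain Monte Carlo algorithms for hard-sphere systems. *Phys. Rev. E* 80, 056704, 2009.

[6] J.-M. Bony. Calcul symbolique et propagation des singularités pour les équations aux dérivées partielles non linéaires. *Ann. Sci. École Norm. Sup.* 14, 1981.

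[7] A. Bouchard-Côté, S. J. Vollmer and A. Doucet. The bouncy particle sampler: a nonreversible rejection-free Markov chain Monte Carlo method. *J. Amer. Statist. Assoc.* 113, 2018.

[8] Y. Cao, J. Lu and L. Wang. On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics. *Arch. Ration. Mech. Anal.* 247, 2023.

[9] Y. Chen and R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. *FOCS*, 2022.

[10] J. Dolbeault, C. Mouhot and C. Schmeiser. Hypocoercivity for linear kinetic equations conserving mass. *Trans. Amer. Math. Soc.* 367, 2015.

[11] A. Eberle and F. Lörler. Non-reversible lifts of reversible diffusion processes and relaxation times. arXiv:2402.05041, 2024.

[12] A. Eberle and F. Lörler. Convergence rates of self-repellent random walks, their local time and Event Chain Monte Carlo. arXiv:2511.23453, 2025.

[13] N. Grunewald, F. Otto, C. Villani and M. G. Westdickenberg. A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. *Ann. Inst. H. Poincaré Probab. Statist.* 45, 2009.

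[14] R. Kannan, M. W. Mahoney and R. Montenegro. Rapid mixing of several Markov chains for a hard-core model. *ISAAC*, 2003.

[15] A. Kuchukova, S. S. Vempala and D. J. Zhang. Sampling sphere packings with continuum Glauber dynamics. arXiv:2601.18748, 2026.

[16] Z. Lei, W. Krauth and A. C. Maggs. Event-chain Monte Carlo with factor fields. *Phys. Rev. E* 99, 043301, 2019.

[17] J. Lu and L. Wang. On explicit $L^2$-convergence rate estimate for piecewise deterministic Markov processes in MCMC algorithms. *Ann. Appl. Probab.* 32, 2022.

[18] S.-L. Lu and H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. *Comm. Math. Phys.* 156, 1993.

[19] A. C. Maggs and W. Krauth. Large-scale dynamics of event-chain Monte Carlo. *Phys. Rev. E* 105, 015309, 2022.

[20] M. Michel, S. C. Kapfer and W. Krauth. Generalized event-chain Monte Carlo: constructing rejection-free global-balance algorithms from infinitesimal steps. *J. Chem. Phys.* 140, 054116, 2014.

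[21] A. Monemvassitis, A. Guillin and M. Michel. PDMP characterisation of event-chain Monte Carlo algorithms for particle systems. arXiv:2208.11070, 2022.

[22] P. Monmarché and L. Wang. On the entropic convergence for piecewise deterministic samplers: speedup and obstruction. arXiv:2606.26086, 2026.

[23] O. Penrose. Convergence of fugacity expansions for classical systems. In *Statistical Mechanics: Foundations and Applications*, Benjamin, 1967.

[24] E. A. J. F. Peters and G. de With. Rejection-free Monte Carlo sampling for general potentials. *Phys. Rev. E* 85, 026703, 2012.

[25] E. Pulvirenti and D. Tsagkarogiannis. Cluster expansion in the canonical ensemble. *Comm. Math. Phys.* 316, 2012.

[26] D. Ueltschi. Cluster expansions and correlation functions. *Moscow Math. J.* 4, 2004.

[27] P. Vanetti, A. Bouchard-Côté, G. Deligiannidis and A. Doucet. Piecewise-deterministic Markov chain Monte Carlo. arXiv:1707.05296, 2017.

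[28] L. Wu. Poincaré and transportation inequalities for Gibbs measures under the Dobrushin uniqueness condition. *Ann. Probab.* 34, 2006.
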